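\documentclass[11pt]{amsart}
\usepackage{amssymb,bm}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{bigtheorem}{Theorem}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\LL}{\mathbb L}
\newcommand{\kk}{{\bm k}}
\newcommand{\co}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\hZ}{\widehat{\mathcal Z}}
\newcommand{\hM}{\widehat{\mathcal M}}
\newcommand{\hw}{\widehat{\bm\omega}}
\newcommand{\hth}{\widehat\theta}
\newcommand{\UU}{\mathrm U}
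\newcommand{\Exc}{\mathrm{Exc}}
\newcommand{\Pap}{\mathrm{Pap}}
\newcommand{\Pet}{\mathrm{Pet}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\one}{\mathbf 1}

\title[Arithmetic theta lifts and special subvarieties]{Arithmetic theta lifts and heights of special subvarieties of unitary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Gross-Zagier formula for special subvarieties of every dimension in a compactified unitary Shimura variety of signature $(n-1,1)$. The height of the subvariety attached to any indefinite subspace of dimension $r$, or to any negative line, with respect to $r$ arithmetic theta lifts is the central derivative of a Rankin-Selberg integral on $\UU(r,r)$. For a line that splits the lattice this is a theorem of Bruinier-Howard-Kudla-Rapoport-Yang. We deduce the formula from an arithmetic Siegel-Weil formula for products of special divisors, which includes improper intersections and holds at every prime.
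\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\kk\subset\C$ be an imaginary quadratic field whose discriminant $-D$ is odd, let $\chi_\kk$ be its quadratic character, and put $\delta=\sqrt{-D}$. Let $V$ be a $\kk$-hermitian space of signature $(n-1,1)$, with $n\ge3$, containing a self-dual lattice $L$. We write $Q(x)=\langle x,x\rangle$.

\subsection{Arithmetic theta lifts}

Denote by $\cS^*$ the compactified Kr\"amer model of the associated Shimura variety. It is regular and proper over $\co_\kk$, of relative dimension $n-1$. Bruinier, Howard, Kudla, Rapoport and Yang \cite{BHKRY1} proved the modularity of a series $\sum\hZ^{\rm tot}(m)q^m$ of arithmetic divisors on $\cS^*$. Its Petersson product with $g\in S_n(\Gamma_0(D),\chi_\kk^n)$ is the \emph{arithmetic theta lift} $\hth(g)$. Theorem A of \cite{BHKRY2}, which builds on \cite{BHY}, is the formula
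\begin{equation}\label{old}
[\hth(g):\cY_{\rm sm}]=-\deg_\C(\cY_{\rm sm})\cdot L'(\tilde g,\theta_\Lambda,0).
\end{equation}
The small CM cycle $\cY_{\rm sm}$ comes from an orthogonal splitting $L=L_0\oplus\Lambda$ in which $L_0$ is negative of rank one. We remove both the condition on the rank and the splitting hypothesis.

The formula is simplest on the Pappas model, which is obtained from $\cS^*$ by contracting the components $\Exc_\sigma$ of an exceptional divisor $\Exc$ in characteristics dividing $D$. Each $\Exc_\sigma$ carries a definite lattice of special homomorphisms, with theta series $\vartheta_\sigma$. If $\hw$ is the metrized bundle of weight one modular forms, the classes
\[
\hth_\Pap(g)=\hth(g)-\tfrac12\sum_\sigma\langle\vartheta_\sigma,g\rangle_\Pet\Exc_\sigma,\qquad
\hw_\Pap=\hw-(\tfrac12\Exc,-\log D)
\]
come from the Pappas model \cite[Theorem C]{BHKRY1}.

\subsection{Central derivatives and special subvarieties}

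Let $W\subset V$ be \emph{any} subspace of signature $(r-1,1)$, with $1\le r\le n$, and put $U=W^\perp$. The Shimura variety $Y_W$ of $W$ has dimension $r-1$ and maps to $\cS^*$. Let $\cY_W$ be the normalization of $\cS^*$ in $Y_W$, and set
\[
\deg_\C(\cY_W)=\int_{Y_W(\C)}c_1(\hw)^{r-1}.
\]
In \S\ref{ss:sections} we attach to $(L,W)$ a function $\cE_W(\vec\tau,s)$ of $r$ points in the upper half plane. It is the diagonal restriction of an incoherent Eisenstein series of weight $r$ on $\UU(r,r)$, contracted with the theta series of $U$. For $g_1,\dots,g_r\in S_n(\Gamma_0(D),\chi_\kk^n)$ define
\[
L(g_1,\dots,g_r,W,s)=\langle\cE_W(s),g_1\otimes\cdots\otimes g_r\rangle_\Pet .
\]
This vanishes at $s=0$.

\begin{bigtheorem}\label{A}
For every $W$ and all $g_1,\dots,g_r$,
\[
[\hth_\Pap(g_1)\cdots\hth_\Pap(g_r):\cY_W]=\frac{(-1)^r}2\deg_\C(\cY_W)\cdot L'(g_1,\dots,g_r,W,0).
\]
The height $[\hth(g_1)\cdots\hth(g_r):\cY_W]$ is obtained by adding the finite sum
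\[
2^{-r}\sum_\sigma[\Exc_\sigma^r:\cY_W]\prod_i\langle\vartheta_\sigma,g_i\rangle_\Pet .
\]
\end{bigtheorem}

When $r=1$ and $W$ splits $L$, this is \eqref{old}; see Remark \ref{rem:old}. Other lines give small CM cycles of arbitrary conductor. Taking $W=V$ gives every top intersection number of arithmetic theta lifts.

\subsection{An arithmetic Siegel-Weil formula}

Let $\hZ(m,v)$ be the Pappas version of the $m$-th special divisor, endowed with Kudla's Green function (\S\ref{ss:green}). We write Fourier expansions as $F(\vec\tau)=\sum F_{\vec m}(\vec v)q_1^{m_1}\cdots q_r^{m_r}$, with $v_i=\mathrm{Im}(\tau_i)$.

\begin{bigtheorem}\label{B}
For every $W$, all $m_i\in\Z$ and all $v_i>0$,
\[
[\hZ(m_1,v_1)\cdots\hZ(m_r,v_r):\cY_W]=\frac{(-1)^r}2\deg_\C(\cY_W)\cdot\cE'_{W,\vec m}(\vec v,0).
\]
This also holds for $n=1$ and $n=2$.
\end{bigtheorem}

The split case with $r=1$ is due to Ehlen-Sankaran \cite[Theorem 1.6]{ES}; see \cite{Guo} for recent work on small CM cycles. For $W=V$, Kudla's program predicts an identity for each hermitian matrix $T$ with diagonal $\vec m$. Nonsingular $T$ are treated in \cite{Liu,GS,LZ,HLSY}, corank one in \cite{Chen}, and the most degenerate terms in \cite{BH}. Formulas containing all singular terms are known for curves \cite{KRY,SSY}, and Chen-Zhu \cite{CZ} recently proved one for the product of two modular curves. Theorem \ref{B} holds in every dimension, and it has no boundary correction.

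\subsection{Noncentral derivatives}

Suppose now that $L=(L\cap W)\oplus\Lambda$. For $0\le k<r$, define $L(g_1,\dots,g_k,W,s)$ as before, using the Eisenstein series of weight $r$ on $\UU(k,k)$.

\begin{bigtheorem}\label{C}
The function $L(s)=L(g_1,\dots,g_k,W,s)$ is holomorphic at $0$, and
\[
[\hth(g_1)\cdots\hth(g_k)\,\hw_\Pap^{r-k}:\cY_W]
=(-1)^k\big(\deg_\C(\cY_W)L'(0)+[\hw_\Pap^r:\cY_W]L(0)\big).
\]
\end{bigtheorem}

The arithmetic volume on the right is computed by Bruinier-Howard \cite{BH}. For $k=1$, the function $L(s)$ is a convolution of $g_1$ with $\theta_\Lambda$. For $k=2$ and $W=V$ it is a doubling integral, and the theorem is an inner product formula for arithmetic theta lifts.

\subsection{The method}

We work at one prime $p$, modulo logarithms of the other primes, as in \cite{Hor}. For $W=V$, the difference of the two sides of Theorem \ref{B} is a modular form in the last variable. Its coefficients of index prime to $p$ vanish by induction on $n$, and this forces the form to vanish. General $W$ are then reached by a descending induction, which rests on a flatness lemma.

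The first induction is modeled on W.~Zhang's proof of the arithmetic fundamental lemma \cite{Zha}, and on \cite{LZ}. The subtraction of a CM cycle in \S\ref{ss:mod} is an idea of \cite{MZ,Qiu}, and the embedding used there is taken from \cite{HSY}. The lowering identity of \S\ref{ss:lower} is that of Garcia-Sankaran \cite{GS}, and is used on a noncompact variety in \cite{CZ}. Limits as $v\to\infty$ play a similar role in \cite{Chen}.

Our results have two limitations. We do not separate Theorem \ref{B} into terms indexed by $T$. We also do not treat the compact subvarieties attached to CM fields larger than $\kk$, such as the big CM cycles of \cite{BHKRY2}.

\section{Arithmetic divisors}

Until the end of \S\ref{s:proof} we fix a prime $p$, and put $\co_{(p)}=\co_\kk\otimes\Z_{(p)}$. Let $\LL\subset\C$ be the $\Qb$-span of $\{\log\ell:\ell\ne p\}$, and write $\equiv$ for congruence modulo $\LL$. Heights over $\co_{(p)}$ with algebraic coefficients lie in $\C/\LL$.

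We use the heights of \cite{BKK}, which allow log-log singularities, with the normalization of \cite{BHKRY2}. Thus complex points are taken over $\kk\subset\C$, and $[\hM\cdot(0,f):\cY]=\int_{\cY(\C)}f\,c_1(\hM)$.

\subsection{Integral models}

Now let $V$ be any space of signature $(n-1,1)$, with $n\ge1$, together with a self-dual lattice $L_p\subset V_p$. Let $K=K_pK^p\subset\UU(V)(\A_f)$, where $K_p$ is the stabilizer of $L_p$.

The Kr\"amer model $\cS=\cS(V)$ over $\co_{(p)}$ classifies pairs $(A_0,A)$ as in \cite[\S2.3]{BHKRY1}, with $A$ taken up to prime-to-$p$ isogeny and given a $K^p$-level structure. Its complex fiber is a finite union of copies of
\[
\UU(V)(\Q)\backslash\mathcal D\times\UU(V)(\A_f)/K,
\]
where $\mathcal D$ is the ball of negative lines. Translating $(L_p,K)$ by an element of $\UU(V)(\A_f)$ gives the same model.

Our identities are unaffected by passing to finite covers. We therefore shrink $K^p$ and add level structure on $A_0$ when convenient, and assume that the toroidal compactification $\cS^*$ is a projective scheme. A \emph{special homomorphism} is an element of $\Hom_{\co_\kk}(A_0,A)\otimes\Z_{(p)}$.

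We use the following facts. The first two are proved in \cite[\S\S2--3]{BHKRY1} and \cite{Ho,HSY} for self-dual level. The proofs use completed local rings and boundary charts over $\co_{(p)}$, and do not depend on the data away from $p$.

\begin{enumerate}
\item[(S1)] The scheme $\cS^*$ is regular and flat, with boundary smooth over $\co_{(p)}$. If $n\ge2$, each geometric component of $\Exc$ is a $\mathbb P^{n-1}$ on which $\bm\omega$ and $\co(\Exc)$ have degrees $-1$ and $-2$. Contracting these gives the Pappas model, whose geometric fibers are normal if $n\ge3$. If $n=1$, then $\cS^*$ is finite \'etale and $\Exc=\mathrm{div}(\delta)$.

\item[(S2)] The locus $\cZ(x)$ to which a nonzero special homomorphism $x$ deforms is a Cartier divisor. It is flat if $p\nmid D$ and $n\ge3$. There is a canonical isomorphism
\[
\co(\cZ(x))|_{\cZ(x)}\cong\bm\omega^{-1}(\Exc)|_{\cZ(x)}.
\]
Over $\C$ it is induced by the section $z\mapsto\pm\delta^{-1}\langle z,x\rangle$ of $\bm\omega^{-1}$.

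\item[(S3)] Give $Y_W$ the level $K_W=K\cap\UU(W)(\A_f)$. The preimage of the boundary in $\cY_W$ contains no vertical divisor. If $L_p\cap W_p$ is self-dual, then $\cY_W=\cS^*(W)$. These follow from the flatness of the boundary and the functoriality of toroidal compactifications \cite[\S4.1]{MP}.
\end{enumerate}

Let $S^p(V)$ be the space of $\Qb$-valued Schwartz functions $\varphi=\one_{L_p}\otimes\varphi^p$ on $V(\A_f)$. We always take $K$ to fix the functions under discussion. For $m>0$, let $\cZ(m,\varphi)$ be the closure in $\cS^*$ of the divisor given \'etale locally by $\sum_{Q(x)=m}\varphi^p(x)\cZ(x)$. Put
\[
\cZ_\Pap(m,\varphi)=\cZ(m,\varphi)-\frac12\sum_\sigma\sum_{Q(x)=m}\varphi^p(x)\,\Exc_\sigma,
\]
where $x$ runs over the special homomorphisms at $\sigma$. For $m\le0$ put $\cZ_\Pap(m,\varphi)=0$. By (S1) and (S2), both $\cZ_\Pap(m,\varphi)$ and $\bm\omega_\Pap$ are numerically trivial on $\Exc$.

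\subsection{Green functions at the boundary}\label{ss:green}

Let $x_z$ be the projection of $x$ to $z\in\mathcal D$. Put $R(x,z)=|Q(x_z)|$ and $\beta(y)=\int_1^\infty e^{-ya}da/a$. Kudla's Green function \cite{Ku} is
\[
\xi(m,v,\varphi)(z,h)=\sum_{x\ne0,\ Q(x)=m}\varphi(h^{-1}x)\beta(4\pi vR(x,z))-\delta_{m,0}\varphi(0)\log v .
\]
Throughout we abbreviate $X=1/(4\pi v)$.

At a cusp write $V=\kk e\oplus V_0\oplus\kk e'$, with $e,e'$ isotropic and $\langle e,e'\rangle=1$. A line $z$ is spanned by a vector $\zeta e+w+e'$ of norm $-t$, where $t=-2\mathrm{Re}\,\zeta-Q(w)$. If the center of the unipotent radical translates $\zeta$ by $\nu\delta\Z$, then $2\pi t/(\nu\sqrt D)$ is locally a Green function of the usual smooth type for the boundary. For each boundary component $B$ we fix a smooth arithmetic divisor $\widehat B=(B,g_B)$.

The function $1/t$ is continuous and plurisubharmonic. Extend it to $\cS^*(\C)$ by a cutoff, and choose a K\"ahler form $\Omega_0$ so large that
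\[
\Omega^*=\Omega_0+dd^c(1/t)
\]
is positive. Near the boundary $\Omega^*$ is comparable to $\Omega_0+t^{-3}dt\wedge d^ct$. In particular, $t$ is integrable for its volume form. Let $\|\cdot\|$ be the supremum norm on $(1,1)$-forms defined by $\Omega^*$.

\begin{lemma}\label{lem:boundary}
There are $b_B(m,\varphi)\in\Qb$, vanishing for $m<0$, such that
\[
\hZ(m,v,\varphi)=\Big(\cZ_\Pap(m,\varphi)+X\sum_Bb_B(m,\varphi)B,\ \xi(m,v,\varphi)\Big)-\delta_{m,0}\varphi(0)\hw_\Pap
\]
is a class in the sense of \cite{BKK} whose metric is continuous on $\cS^*(\C)$. Its Chern form $c(m,v,\varphi)$ satisfies, for some $A$,
\[
\sum_m\|c(m,v,\varphi)\|e^{-2\pi mv}=O\big((v+v^{-1})^A\big).
\]
\end{lemma}

\begin{proof}
The Chern forms are the coefficients of the Kudla-Millson theta series \cite{KM}, so only the cusps need attention. The calculation refines that of \cite[\S3.7]{Ho2}. Take $w$ bounded, and write $x=ae+x_0+ce'$.

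The majorant $Q(x)+2R(x,z)$ is at least $t|c|^2/2$. Hence the terms with $c\ne0$ and their invariant derivatives are $O(t^{-N})$ for every $N$. So is their total contribution to the theta series, with an implied constant polynomial in $v^{\pm1}$.

The terms with $c=0$ and $x_0$ fixed are combinations of sums of the following form, where $\mathfrak a$ is a fractional ideal and $y=a_0+\langle x_0,w\rangle$. Poisson summation gives
\begin{multline}\label{poisson}
\sum_{a\in\mathfrak a}\beta\Big(\frac{4\pi v|a+y|^2}t\Big)\\
=G_{\mathfrak a}(y)+\frac1{\mathrm{vol}(\C/\mathfrak a)}\Big(\frac t{4v}-\sum_{\alpha\ne0}\frac{e^{-\pi t|\alpha|^2/4v}e^{2\pi i\alpha\cdot y}}{\pi|\alpha|^2}\Big).
\end{multline}
Here $\alpha$ runs over the Euclidean dual of $\mathfrak a$, and $G_{\mathfrak a}$ is the mean zero Green function of the origin in $\C/\mathfrak a$.

The term $G_{\mathfrak a}$ accounts for the special divisor, which near the boundary is cut out by equations in $w$ alone. The last sum decreases rapidly. The middle term accounts for the boundary, and gives
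\[
b_B(m,\varphi)=\nu\sum_{Q(x_0)=m}\int_{\widehat\kk}\varphi(h^{-1}(ae+x_0))\,da,\qquad\mathrm{vol}(\widehat\co_\kk)=1.
\]
This is unchanged when $h$ is multiplied by an element that rescales $e,e'$ and fixes $V_0$. The Galois group permutes the geometric components of $B$ through such elements \cite[\S\S3.1--3.2]{BHKRY1}, so $b_B$ is well defined.

When the term $x=0$ must be omitted, subtract it from \eqref{poisson} and let $y\to0$. This replaces $G_{\mathfrak a}(y)$ by $-\log(t/v)$ plus a constant, which cancels the singularity of $\hw^{-1}$. Continuity follows.

The first two terms of \eqref{poisson} have Chern forms with constant coefficients in $w$. The contribution of each of the three terms has norm polynomially bounded in $Q(x_0)$ and $v^{\pm1}$. Summing over $x_0$ with the weights $e^{-2\pi vQ(x_0)}$ proves the estimate.
\end{proof}

The analytic assertions hold for all levels and all Schwartz functions. The same calculation shows that $\xi$, away from its divisor, is $O(t)$, as is the Siegel theta function
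\[
\Theta(\tau,\varphi)=\sum_x\varphi(h^{-1}x)e^{-4\pi vR(x,z)}q^{Q(x)}.
\]
A height involving $\hZ(m,v,\varphi)$ lies in $\C/\LL$ when $X\in\Q$. As a function of a real variable $v$, it is defined modulo $\LL+\LL X$.

\subsection{The pullback formula}

For self-dual level the next result is \cite[Theorem 1.3]{HSY}.

\begin{proposition}\label{prop:pullback}
Suppose that $L_p\cap W_p$ is self-dual and that $\varphi=\varphi_W\otimes\varphi_U$. The pullback of $\hZ(m,v,\varphi)$ to $\cS^*(W)$ is
\[
\sum_{u\in U}\varphi_U(u)\,\hZ(m-Q(u),v,\varphi_W).
\]
The terms with $Q(u)>m$ form a uniformly convergent series of functions.
\end{proposition}

\begin{proof}
On the interior, the morphism adds to $A$ a factor $A_0\otimes(U\cap L_p)$. It preserves $\hw$ and $\Exc$, and each $\vartheta_\sigma$ factors accordingly. Special homomorphisms decompose as $x=x_0+u$.

If $x_0\ne0$, then $\cZ(x)$ and its Green function pull back to those of $x_0$. If $x_0=0$ and $u\neq 0$, use (S2). The section appearing there has squared norm $4\pi e^\gamma R(x,z)/D$, while $\beta(y)=-\log(e^\gamma y)+o(1)$ as $y\to0$. So $x$ contributes $-\hw+(\Exc,-\log Dv)$. After subtracting $\frac12\Exc$, this is $-\hw_\Pap-(0,\log v)$.

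The two sides are thus isometric over the interior. Both metrics are continuous and the boundary is horizontal, so the isometry extends.
\end{proof}

\subsection{A flatness lemma}

Let $H$ be the self-dual hyperbolic plane over $\co_\kk$ or its completions.

\begin{lemma}\label{lem:witt}
Let $U\subset V_p$ be a nondegenerate subspace, and put $M=L_p\cap U$. Write $M=M_0\oplus M_1$, where $M_0$ is a maximal self-dual summand and $M_1$ has rank $d_1$.
\begin{enumerate}
\item Two self-dual lattices with the same intersection with $U$ are conjugate under $\UU(U^\perp)$.
\item The complement of $M_0$ in $L_p$ has $H^{d_1}$ as an orthogonal summand.
\item Every integral lattice $M'$ with $M\subset M'\subset U$ is the intersection of $U$ with a self-dual lattice.
\end{enumerate}
\end{lemma}

\begin{proof}
As $D$ is odd, the trace $\co_{\kk,p}\to\Z_p$ is surjective. Consequently all self-dual lattices in $V_p$ are isometric \cite{Jac}, and an isometry between direct summands of a self-dual lattice extends to the lattice \cite{Fi}. This gives (1).

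Modulo the radical of $\co_{\kk,p}$, the lattice $M_1$ is totally isotropic. Hensel's lemma then gives (2).

For (3), write $M'=M_0\oplus M_1'$. The Gram matrix of $M_1'$ is $C+C^*$ for some integral $C$, and the graph of $C$ embeds $M_1'$ as a direct summand of $H^{d_1}$. So $M'$ embeds as a direct summand of $L_p$. Now extend this embedding to an isometry of $V_p$.
\end{proof}

\begin{lemma}\label{lem:flat}
Suppose that $M$, as above, has rank $d<n$. Let $y=(A_0,A)$ be a geometric point of the Pappas model in characteristic $p$. If its special homomorphisms contain a lattice whose completion is isometric to $M$, then the closure of $y$ has dimension at most $n-d-1$.
\end{lemma}

\begin{proof}
Write $\dim y$ for this dimension. A special homomorphism of unit norm splits a factor $A_0$ off $A$. The complement is a point of a Pappas model of rank $n-1$, of the same dimension as $y$. (For $p\mid D$, the signature condition says that $\delta$ has rank at most one on the Lie algebra, and this passes to factors.)

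Suppose first that $p$ is nonsplit and $A$ is supersingular. After splitting off $M_0$, we may assume that $H^d\subset L_p$, so $2d\le n$. The supersingular locus has dimension $\lfloor(n-1)/2\rfloor\le n-d-1$, with one exception; see \cite{VW,RTW}, and \cite{Zhu} for $p=2$. The exception is that $p\mid D$, $n$ is even, and $V_p$ is not split. The dimension is then $n/2$, but $d\le n/2-1$, so the bound still holds.

In all other cases we claim that $N=\Hom_{\co_\kk}(A_0[p^\infty],A[p^\infty])$ is self-dual. For split $p$ this follows from the connected-\'etale sequence. For nonsplit $p$, consider the self-dual $F$-crystal of $\co_\kk$-linear maps between the Dieudonn\'e modules. Measured with a uniformizer of $\kk_p$, its Hodge slopes are $0$, apart from at most one $-1$ and one $1$.

The Newton slopes are symmetric and not all zero. So the negative ones sum to $-1$, and the Newton polygon meets the Hodge polygon at both ends of its slope zero segment. The Newton-Hodge decomposition \cite[\S1.6]{Katz}, whose proof also works over a ramified extension of the Witt vectors, makes the slope zero part a unit root direct summand. This summand is orthogonal to the others and is spanned by $N$. The claim follows.

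Thus $A_0[p^\infty]\otimes N$ is an orthogonal factor of $A[p^\infty]$. Replacing $N$ by another self-dual lattice $N'\subset N_\Q$ gives an isogenous point $y'$ of the Pappas model. Each of $y$ and $y'$ is defined over any algebraically closed field of definition of the other, so $\dim y'=\dim y$.

The given homomorphisms span a $\kk$-space of dimension $d$. It has an orthogonal basis whose norms are $p$-adic units, except possibly for the last vector when $p$ is inert. Choose $N'$ to contain the basis vectors of unit norm, and split them off $y'$. If there are $d$ of them, we are done. Otherwise $p$ is inert, and we obtain a point on a special divisor in rank $n-d+1$. This rank is at least $3$, since the point is not supersingular. The divisor is flat by (S2), which gives the bound.
\end{proof}

\section{Eisenstein series}

This section provides the two analytic inputs to the induction: a differential equation in the last variable, and a limit as that variable tends to the cusp.

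\subsection{Siegel-Weil sections}\label{ss:sections}

Let $G_k=\UU(k,k)$ act on row vectors, with Siegel parabolic $P_k$ and the usual elements $m(a)$, $n(b)$ and $w=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Fix a Hecke character $\chi$ of $\kk$ extending $\chi_\kk$, with $\chi_\infty(z)=\bar z/|z|$. It takes algebraic values on finite ideles. For $W$ of dimension $r$, let $\omega_W$ be the Weil representation defined by $\chi^r$ and the standard additive character $\psi$. For $H$ we use the trivial character in place of $\chi^2$.

If $g\in G_k(\A)$ and $g_\infty$ has bottom row $(c,d)$, put
\[
\eta(g)=|\det(ci+d)|^{-2}\cdot\omega_H(g_f)\one_{\widehat H^k}(0).
\]
A partial Fourier transform shows that the finite factor is the volume of
\[
\{y\in\widehat\kk^k:(0,y)g_f\in\widehat\co_\kk^k\oplus\delta^{-1}\widehat\co_\kk^k\},
\]
normalized to be $1$ at the identity. Hence $\eta_\ell$ takes values in $\ell^\Z$, and $\eta$ is right invariant under the stabilizer $\mathcal K$ of the lattice $\widehat\co_\kk^k\oplus\delta^{-1}\widehat\co_\kk^k$.

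If $N$ is self-dual at $\ell$, then $\one_{N^k}$ is an eigenvector of $\mathcal K_\ell$. This is standard for $\ell\nmid D$. For $\ell\mid D$ it holds because $\ell$ is odd and the tensor product of the two lattices is symplectically self-dual.

For $W$ of signature $(r-1,1)$ and $\phi\in S(W(\A_f)^k)$, define
\begin{gather*}
\Phi(g,s,\phi)=\det(ci+d)^{-r}\cdot\omega_W(g_f)\phi(0)\cdot\eta(g)^s,\\
E(\vec\tau,s,\phi)=\prod_iv_i^{-r/2}\sum_{\gamma\in P_k(\Q)\backslash G_k(\Q)}\Phi(\gamma g_{\vec\tau},s,\phi).
\end{gather*}
Here $g_{\vec\tau}$ is the usual element of $P_k(\R)$ sending $i$ to $\mathrm{diag}(\vec\tau)$. By construction, at a finite place and an integer $s=j\ge0$, the section $\Phi$ is the Siegel-Weil section of $\phi$ tensored with the characteristic function of $(H^j)^k$.

For $V=W\oplus U$ and $\vec\varphi=\varphi_1\otimes\cdots\otimes\varphi_k$, set
\[
\cE_W(\vec\tau,s,\vec\varphi)=\sum_{\vec u\in U^k}E\big(\vec\tau,s,\vec\varphi(\,\cdot+\vec u)\big)\prod_iq_i^{Q(u_i)}.
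\]
The series of the introduction are those with all $\varphi_i=\one_{\widehat L}$. They have weight $n$ and character $\chi_\kk^n$ for $\Gamma_0(D)$ in each variable.

Until \S\ref{ss:C} we take $k=r$. Then $\Phi$ lies in the normalized degenerate principal series $I_r(s)$ with character $\chi^r$. We use the following results.

\begin{enumerate}
\item[(E1)] Eisenstein series of smooth sections are meromorphic in $s$, and holomorphic at $0$. Away from the poles they depend continuously on the section, locally uniformly in $s$ \cite{Lap}.

\item[(E2)] At a finite place, $I_r(0)$ is spanned by the Siegel-Weil sections of the hermitian spaces of dimension $r$ \cite{KS}. The Eisenstein series of an incoherent collection of such spaces vanishes at $s=0$ \cite{Tan}.

\item[(E3)] For a global space of dimension $r$, the value at $s=0$ is twice the regularized theta integral, formed with total mass one \cite[Theorem 4.2]{Ich}. The regularization is by a Hecke operator of the unitary group, so it does not change the integral of an integrable theta function.
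\end{enumerate}

\subsection{The lowering operator}\label{ss:lower}

Fix the first $r-1$ triples $(m_i,v_i,\varphi_i)$, write $(m,v,\varphi)$ for the last, and put
\[
\mu=\bigwedge_{i<r}c(m_i,v_i,\varphi_i),\qquad C_W=\frac{(-1)^r}2\deg_\C(\cY_W).
\]
Call $(m,\varphi)$ \emph{proper} if $\varphi$ vanishes on the nonzero vectors of norm $m$ in $U$. This is automatic if $W=V$.

\begin{proposition}\label{prop:lower}
If $(m,\varphi)$ is proper, then
\[
C_W\cdot\cE'_{W,\vec m}(\vec v,0,\vec\varphi)-\int_{Y_W(\C)}\xi(m,v,\varphi)\,\mu
\]
is independent of $v$. It is zero if $m<0$.
\end{proposition}

\begin{proof}
Let $\mathsf L=-2iv^2\partial/\partial\bar\tau_r$, and let $c(\tau,\varphi)$ be the Kudla-Millson series. The operator $\mathsf L$ takes $\sum\xi(m,v,\varphi)q^m$ to $-v\Theta$. For the first claim it therefore suffices to prove
\begin{equation}\label{lowering}
C_W\cdot\mathsf L\cE_W'(\vec\tau,0,\vec\varphi)=-\int_{Y_W(\C)}v\,\Theta(\tau_r,\varphi)\bigwedge_{i<r}c(\tau_i,\varphi_i).
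\end{equation}
We allow arbitrary Schwartz functions here. By linearity the theta series of $U$ factor out, so assume $W=V$.

Let $T_+$ and $T_-$ be the positive semidefinite Gram matrices of the components of $x\in W_\R^r$ in $z^\perp$ and in $z$. In orthonormal coordinates at $z$, the Kudla-Millson form of a vector with positive component $x_+$ is a Gaussian times the form with matrix $-(1-4\pi x_+x_+^*)$. The form $c_1(\hw)$ has matrix $1$. So the integrand is $(-c_1(\hw))^{r-1}$ times the theta function of
\[
\tilde\phi(x)=e^{-2\pi\mathrm{tr}(T_++T_-)}\sum_{I\subset\{1,\dots,r-1\}}(-4\pi)^{|I|}\frac{(r-1-|I|)!}{(r-1)!}\det(T_+)_I,
\]
where the subscript denotes a principal minor. This theta function is integrable, by Lemma \ref{lem:boundary} and the bound $\Theta=O(t)$.

We compute the Siegel-Weil section of $\tilde\phi$ at $wn(b)$. Put $\Sigma=(-2\pi i(b+i))^{-1}$. By the formulas of Cauchy-Binet and Wick, the mean of $\det(T_+)_I$ against the Gaussian $e^{2\pi i\,\mathrm{tr}((b+i)T_+)}$ is
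\[
\frac{(r-1)!}{(r-1-|I|)!}\det\Sigma_I.
\]
The sum over $I$ is thus the leading minor of size $r-1$ of $1-4\pi\Sigma=(b-i)(b+i)^{-1}$. The Gaussian itself contributes $\det(b+i)^{1-r}\det(b-i)^{-1}$, up to a constant. By Cramer's rule, the section is proportional to
\begin{equation}\label{sharp}
\det(b+i)^{-r}\big((b+i)(b-i)^{-1}\big)_{rr}.
\end{equation}

On the other hand $\mathsf L\Phi_\infty(s)=s\Phi^\sharp(s)$, where $\Phi^\sharp(s)=\Phi_\infty(s)\cdot\mathsf L\log\eta$. Differentiating $\log(\prod v_i/|\det(\tau+b)|^2)$ at $\tau=i$ shows that $\Phi^\sharp(wn(b),0)$ is also \eqref{sharp}. The open cell is dense and both sections equal $1$ at the identity, so they agree. Now \eqref{lowering} is (E3).

If $m<0$, both terms tend to $0$ as $v\to\infty$. This follows from moderate growth for the first, and from dominated convergence for the second.
\end{proof}

\subsection{The limit of a Fourier-Jacobi coefficient}

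Let $r\ge2$. Take $x=x_0+u\in W\oplus U$ with $m_0=Q(x_0)>0$, and put
\[
m=Q(x),\quad W'=W\cap x_0^\perp,\quad U'=U\oplus\kk x_0,\quad M=L_p\cap U_p .
\]
Call $(x,\varphi)$ \emph{admissible} if
\begin{enumerate}
\item[(a)] $L_p\cap U'_p=M+\co_{\kk,p}x$;
\item[(b)] $\varphi^p=\varphi_W^p\otimes\varphi_U^p$, where $\varphi_U^p$ is $1$ at $u$, and is $0$ at every other vector of $U\cap M^\vee$ of norm at most $m$.
\end{enumerate}
Then $(m,\varphi)$ is proper.

Let $h$ run over the finitely many classes in $\UU(W')(\A_f)\backslash\UU(W)(\A_f)/K_W$ with $\varphi(h^{-1}x)\ne0$. The data $(W',hL_p,hKh^{-1})$ and $h\varphi_1,\dots,h\varphi_{r-1}$ define a cycle $\cY_h\to\cS^*$, a constant $C_h$, and a series $\cE_h$. The restriction of $\cZ(m,\varphi)$ to $Y_W$ is the generic fiber of $\sum_h\varphi(h^{-1}x)\cY_h$.

\begin{proposition}\label{prop:FJ}
If $(x,\varphi)$ is admissible and $\vec m'=(m_1,\dots,m_{r-1})$, then
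\[
C_W\lim_{v\to\infty}\cE'_{W,\vec m}(\vec v,0,\vec\varphi)\equiv\sum_h\varphi(h^{-1}x)\,C_h\,\cE'_{h,\vec m'}(v_1,\dots,v_{r-1},0).
\]
\end{proposition}

\begin{proof}
By (b), the terms of $\cE_W$ with $u_r\ne u$ have $Q(u_r)>m$. By moderate growth they disappear in the limit. We are left with the $m_0$-th coefficient in $\tau_r$ of an Eisenstein series, whose section $\Phi$ takes values in Schwartz functions of $(u_1,\dots,u_{r-1})$.

We unfold it as in \cite{Ike,Ich}. Let $w_r$ and $n_r(b)$ lie in the last copy of $G_1$, and put
\[
\mathcal W(g,s)=\int_\A\Phi(w_rn_r(b)g,s)\psi(-m_0b)\,db,\qquad u(\lambda)=m\begin{pmatrix}1&0\\\lambda&1\end{pmatrix}.
\]
Lagrangians containing the last basis vector contribute only to the constant term. So the coefficient is $\sum\mathcal W(u(\lambda)\gamma g,s)$, summed over $\lambda\in\kk^{r-1}$ and $\gamma\in P_{r-1}(\Q)\backslash G_{r-1}(\Q)$. The equation
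\[
v^{-r/2}q_r^{-m_0}\,\mathcal W(u(\lambda)g'g_{\tau_r},s)=\big(\omega_{\kk x_0}(g')\Psi(g',s)\big)(\lambda x_0)
\]
defines a smooth section $\Psi$ of $I_{r-1}(s)$, with values in Schwartz functions on $U'^{\,r-1}$ (Gaussian on $U_\R$). Our coefficient is obtained from $\Psi$ by forming the Eisenstein series in the first factor and the theta series in the second. We examine the local factors of $\Psi$, writing $\Phi_h$ for the section that defines $\cE_h$.

\emph{The real place.} Let $\rho\ge0$ be the imaginary part of $\lambda(g'\cdot i)\lambda^*$. The integral over $b$ is the classical confluent hypergeometric integral. It equals the expression given by $\Psi_\infty=\Phi_{h,\infty}$, multiplied by $c(s)F_v(\rho,s)$, where
\begin{equation}\label{arch}
\begin{aligned}
c(s)&=(-2\pi i)^rm_0^{r-1}(\pi m_0)^s/\Gamma(r+s),\\
F_v(\rho,s)&=\frac{(1+\rho/v)^{-s}}{\Gamma(s)}\int_0^\infty e^{-a}a^{s-1}\Big(1+\frac a{4\pi m_0(v+\rho)}\Big)^{r+s-1}da .
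\end{aligned}
\end{equation}
The function $F_v$ is entire in $s$. Locally uniformly in $s$, the difference $F_v-1$ and each of its $\rho$-derivatives is $O((1+\rho)^A/v)$. Hence $\Psi_\infty\to c(s)\Phi_{h,\infty}$ in the smooth topology.

By (E1), and the continuity of the theta distribution, we may pass to the limit uniformly on a small circle about $s=0$. Cauchy's formula lets us do so in the derivative at $0$.

\emph{The finite places at $s=0$.} Give the sphere $Q=m_0$ in $W_\ell$ the measure induced by the self-dual measures, and let $\gamma_\ell$ be the Weil index. Fourier inversion gives
\begin{equation}\label{sphere}
\Psi_\ell(0)=\gamma_\ell\int_{\UU(W'_\ell)\backslash\UU(W_\ell)}\varphi_\ell(h^{-1}x)\,\Phi_{h,\ell}(0)\,dh .
\end{equation}

\emph{The place $p$.} For an integer $j\ge0$, the value $\Psi_p(j)$ is given by \eqref{sphere} with $H^j$ added to $W_p$ and to $L_p$. An element $h$ in the support determines an integral lattice
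\[
M'=h(L_p\oplus H^j)\cap U'_p.
\]
It meets $U_p$ in $M$, and by (a) it contains $L_p\cap U'_p$. By parts (3) and (1) of Lemma \ref{lem:witt}, we have $M'=h_pL_p\cap U'_p$ for some $h_p\in\UU(W_p)$. By (1), the lattice $M'$ determines the double coset of $h_p$, and also that of $h$. Therefore
\[
\Psi_p(j)=\sum_{h_p}w_{h_p}(j)\,\Phi_{h,p}(j)
\]
for some scalars $w_{h_p}(j)$.

At the identity, the $\Phi_{h,p}$ are the characteristic functions of the distinct lattices $M'^{\,r-1}$, and these are linearly independent. Since $\Psi_p(s)$ is a Laurent polynomial in $p^{-s}$, so are the $w_{h_p}$, and the identity holds for all $s$.

\emph{The other primes.} Outside a finite set $S\ni p$, the same argument gives
\[
\Psi_\ell(s)=(1-\chi_\kk(\ell)^r\ell^{-r-2s})\Phi_{h,\ell}(s).
\]
The product of these scalars with $c(s)$ is holomorphic at $0$, and its value there is algebraic. For $\ell\in S\setminus\{p\}$ the integral over $b$ stabilizes, so $\Psi_\ell(s)$ is a finite sum $\eta^s\sum_j\ell^{-js}\Psi_{\ell,j}$, in which the $\Psi_{\ell,j}$ are $\Qb$-valued sections of $I_{r-1}(0)$.

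Now differentiate at $s=0$. The derivatives of $c(s)$, of the Euler product, and of the $w_{h_p}$ are multiplied by values $\cE_h(0)$. These vanish by (E2). The derivatives of the $\ell^{-js}$ are multiplied by Eisenstein series of algebraic sections at $s=0$. By (E2) and (E3), these are $\Qb$-combinations of theta series of definite spaces, so they contribute elements of $\LL$. Thus
\[
\lim_{v\to\infty}\cE'_{W,\vec m}\equiv c(0)\prod_\ell\gamma_\ell\cdot\sum_h\varphi(h^{-1}x)\,\mathrm{vol}(K_Wh^{-1}x_0)\,\cE'_{h,\vec m'} .
\]
The Weil index of $W_\R$ is $-(-i)^r$. Hence $c(0)\prod\gamma_\ell=-\kappa$, where $\kappa=(2\pi)^rm_0^{r-1}/(r-1)!$.

It remains to show that
\[
\deg_\C(\cY_h)=\kappa\cdot\mathrm{vol}(K_Wh^{-1}x_0)\cdot\deg_\C(\cY_W).
\]
Both unitary groups have Tamagawa number $2$, so this holds with some archimedean constant in place of $\kappa$. We compute it by measuring the locus $R<\epsilon$ in two ways. On the real sphere its volume is asymptotic to $(2\pi)^rm_0^{r-2}\epsilon/(r-2)!$. In the ball, its volume per unit volume of the sub-ball of $W'$ is asymptotic to $(r-1)\epsilon/m_0$. The quotient is $\kappa$.
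\end{proof}

\section{The proof of Theorem \ref{B}}\label{s:proof}

\subsection{A preliminary formula}

For $\varphi_i\in S^p(V)$, $m_i\in\Q$ and $4\pi v_i\in\Q_{>0}$, define
\[
\Delta(W,L_p)=\Big[\prod_{i=1}^r\hZ(m_i,v_i,\varphi_i):\cY_W\Big]-C_W\cdot\cE'_{W,\vec m}(\vec v,0,\vec\varphi)\in\C/\LL .
\]

\begin{theorem}\label{thm:local}
We have $\Delta(W,L_p)=0$ for all such data.
\end{theorem}

Theorem \ref{B} follows. Indeed, when all $4\pi v_i$ are rational, the difference of its two sides lies in $\LL$ for every choice of $p$. Logarithms of primes are linearly independent over $\Qb$ by Baker's theorem \cite{Ba}, so the difference is zero. The general case follows by continuity in each $v_i$.

Let $\hM$ be the product of the first $r-1$ factors. If $(m,\varphi)$ is proper, the inductive definition of heights gives
\begin{equation}\label{height}
[\hM\cdot\hZ(m,v,\varphi):\cY_W]=[\hM:\cZ_\Pap(m,\varphi)\cdot\cY_W]+b(m,\varphi)X+\int\xi(m,v,\varphi)\mu .
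\end{equation}
Here $b(m,\varphi)=\sum_Bb_B(m,\varphi)\big([\hM\cdot\widehat B:\cY_W]-\int g_B\mu\big)$. For $m=0$ the first term is to be read as $-\varphi(0)[\hM\cdot\hw_\Pap:\cY_W]$. By Proposition \ref{prop:lower},
\[
\Delta(W,L_p)=a(m,\varphi)+b(m,\varphi)X
\]
with $a(m,\varphi)$ independent of $v$. By the same proposition and symmetry, the desired formula is an exact equality whenever some $m_i<0$.

\begin{lemma}\label{lem:split}
Suppose that $L_p\cap W_p$ is self-dual. If Theorem \ref{thm:local} holds for $W\subset W$, then it holds for $W\subset V$.
\end{lemma}

\begin{proof}
Expand each factor by Proposition \ref{prop:pullback}. The resulting series converges by Lemma \ref{lem:boundary}. Only finitely many terms have all indices nonnegative, and these match modulo $\LL$. The others match exactly.
\end{proof}

\begin{proposition}\label{prop:rec}
If $(x,\varphi)$ is admissible, then
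\[
a(m,\varphi)=\sum_h\varphi(h^{-1}x)\,\Delta(W',hL_p),
\]
where the terms on the right are formed from the triples $(m_i,v_i,h\varphi_i)$ with $i<r$.
\end{proposition}

\begin{proof}
The horizontal part of $\cZ(m,\varphi)\cdot\cY_W$ is $\sum\varphi(h^{-1}x)\cY_h$. It has no boundary component, by the local equations in the proof of Lemma \ref{lem:boundary}.

A vertical component has dimension $r-1$, and meets the interior by (S3). At its geometric generic point we have the special homomorphisms $U\cap L_p$, together with one more, $y$, of norm $m$ and with $\varphi^p(y)\ne0$. The projection of $y$ to $U$ lies in $M^\vee$ and has norm at most $m$, so it equals $u$ by (b). By (a), these homomorphisms span a lattice whose completion is isometric to $L_p\cap U'_p$, of rank $n-r+1$.

By Lemma \ref{lem:flat}, the image of the component in the Pappas model has dimension at most $r-2$. So the component maps into $\Exc$, where $\hM$ has degree zero. The first term of \eqref{height} is therefore $\sum\varphi(h^{-1}x)[\hM:\cY_h]$.

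The integral in \eqref{height} tends to $0$ as $v\to\infty$. Now apply Proposition \ref{prop:FJ}.
\end{proof}

\subsection{The case of dimension zero}

\begin{proposition}\label{prop:one}
Let $n=1$, and let $\mathcal C$ be a connected component of $\cS$. Then
\[
[\hZ(m,v,\varphi):\mathcal C]+\tfrac12\deg_\C(\mathcal C)E'_m(v,0,\varphi)
\]
is an element of $\LL$ independent of $v$. It is zero for $m<0$.
\end{proposition}

\begin{proof}
Twisting $A_0$ and $A$ by the same prime-to-$p$ idele of $\kk$ preserves the expression. These twists permute the components transitively, by the reciprocity law and Hilbert's Theorem 90. We may therefore replace $\mathcal C$ by $\cS$. Proposition \ref{prop:lower} gives the independence of $v$ and the case $m<0$.

Let $m>0$. The coefficient $E_m$ is a product of local Whittaker integrals $\mathcal W_\ell(s)$ and the archimedean factor \eqref{arch}. We have $\mathcal W_\ell(0)=0$ if $V_\ell$ does not represent $m$. If this happens for some $\ell\ne p$, or if $m\notin\Z_p$, then both terms lie in $\LL$.

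Otherwise $p$ is nonsplit, and the positive line $V^*$ that represents $m$ differs from $V$ exactly at $p$ and $\infty$. Let $\vartheta^*$ be its average theta series, formed with $\varphi^p$ and the maximal integral lattice at $p$. Let $\mathcal W_p^*$ be the corresponding local integral. By (E3),
\[
E'_m\equiv2\vartheta_m^*\cdot\mathcal W_p'(0)/\mathcal W^*_p(0).
\]
Put $a=\mathrm{ord}_p(m)$. Summing over the valuation of the variable of integration gives
\[
\begin{array}{lll}
\mathcal W_p(s)=(1+p^{-1-2s})\sum_{j=0}^a(-p^{-2s})^j,&\mathcal W_p^*(0)=-(1+p^{-1})&(p\nmid D),\\[3pt]
\mathcal W_p(s)=\gamma_pp^{-1/2}(p^{-s}-p^{-2(a+1)s}),&\mathcal W_p^*(0)=-2\gamma_pp^{-1/2}&(p\mid D).
\end{array}
\]
In the first case $a$ is odd. Thus $-\frac12E'_m$ is congruent to $(a+1)\vartheta_m^*\log p$ in the first case, and to $(a+\frac12)\vartheta^*_m\log p$ in the second.

At every geometric point of characteristic $p$, the special homomorphisms form the maximal integral $\co_{(p)}$-lattice of $V^*$. Averaging over level structures shows that the weighted number of points of $\cZ(m,\varphi)$ is $\deg_\C(\cS)\vartheta_m^*$. By Gross's theorem \cite{Gr}, each contributes $(a+1)\log p$. If $p\mid D$, the correction by $\frac12\Exc$ subtracts $\frac12\log p$ from each. This settles $m>0$.

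Finally, let $\Lambda(s)=\Lambda(s,\chi_\kk)$ be the completed $L$-function. The local integrals for $m=0$ give
\[
E_0(v,s)=\varphi(0)v^s-v^{-s}\frac{\Lambda(2s)}{\Lambda(-2s)}|D|_p^s\,P(s).
\]
Here $P$ is a rational function over $\Qb$ in finitely many $\ell^{-s}$ with $\ell\ne p$, regular at $s=0$. Since $E_0(v,0)=0$, we have $P(0)=\varphi(0)$. Hence
\[
-\tfrac12E_0'\equiv\varphi(0)\Big(-\log v+2\frac{\Lambda'(0)}{\Lambda(0)}+\tfrac12\log|D|_p\Big).
\]
By the Chowla-Selberg formula, $\hw$ has degree $-2\deg_\C(\cS)\Lambda'(0)/\Lambda(0)$; see \cite[\S2.2]{BHKRY2}. As $(\Exc,-\log D)$ is principal, the case $m=0$ follows.
\end{proof}

\subsection{Modularity}\label{ss:mod}

Let $\Gamma\subset G_1(\Q)$ be generated by $\Gamma_0(D)$ and the Fricke element $w_D=\left(\begin{smallmatrix}0&\delta^{-1}\\\delta&0\end{smallmatrix}\right)$. It lies in $\mathcal K$, and so acts on $S^p(V)$. Fix a finite dimensional $\Gamma$-stable subspace $\mathcal F\subset S^p(V)$; every $\varphi$ lies in one.

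A \emph{modular family} of weight $n$ is a collection of functions $f(\tau,\varphi)$, linear in $\varphi\in\mathcal F$, such that
\[
f(\gamma\tau,\omega_V(\gamma)\varphi)=(c\tau+d)^nf(\tau,\varphi)\qquad(\gamma\in\Gamma).
\]
The Kudla-Millson series is an example, and so is $\cE_W'$ in each of its variables.

\begin{lemma}\label{lem:mod}
Let $n\ge3$. There are finitely many smooth hermitian line bundles $\widehat{\mathcal N}_i$ on $\cS^*$, and decompositions
\[
\hZ(m,v,\varphi)=\sum_ic_i(m,v,\varphi)\widehat{\mathcal N}_i+(0,f(m,v,\varphi)),\qquad c_i\in\Qb+\Qb X,
\]
with the following property. Let $f^\circ$ be $f$ minus its mean on each component of $\cS^*(\C)$. Then $\sum c_iq^m$ and $\sum f^\circ q^m$ are modular families of weight $n$, and they converge absolutely with bounds $O((v+v^{-1})^A)$, uniformly on $\cS^*(\C)$.
\end{lemma}

\begin{proof}
Consider rational divisor classes that are numerically trivial on $\Exc$. Such a class is determined by its generic fiber, since the Pappas model has normal geometric fibers and its Stein factorization is semilocal. The generic fiber is determined by its restriction to the open Shimura variety and by its class in $H^2(\cS^*(\C))$. Indeed, the boundary components are disjoint and have negative normal bundles, so they are independent in cohomology.

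On the open Shimura variety, our generating series is a holomorphic modular form with finite dimensional span \cite{Bo}, \cite[Theorem 3.5]{Liu}. In cohomology it is the class of the Kudla-Millson series. Together with Lemma \ref{lem:boundary}, this gives the $\widehat{\mathcal N}_i$ and the claims about the $c_i$.

Next, suppose $f$ is real and continuous, and smooth off the boundary with $\|dd^cf\|\le1$. Then $\pm f+1/t$ are both $\Omega_0$-plurisubharmonic. The supremum of such a function exceeds its mean by a bounded amount. Hence $\sup|f^\circ|\le C\|dd^cf\|$ for a constant $C$. Apply this to
\[
dd^cf(m,v,\varphi)=c(m,v,\varphi)-\sum_ic_i(m,v,\varphi)\,c_1(\widehat{\mathcal N}_i).
\]
The bound and the modularity of the right side then pass to $\sum f^\circ q^m$.
\end{proof}

Put $\vartheta=\sum_{u\in\co_\kk}q^{u\bar u}$, which is an eigenform for $\Gamma$.

\begin{proposition}\label{prop:mod}
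Let $W=V$ and $n\ge2$. The series
\[
\vartheta(\tau)\cdot\sum_{m\ge0}\big(a(m,\varphi)+b(m,\varphi)X\big)q^m
\]
is the reduction modulo $\LL$ of a modular family of nearly holomorphic modular forms of weight $n+1$ and degree at most one in $X$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:mod} to $V^+=V\oplus\kk$ and $\varphi^+=\varphi\otimes\one_{\widehat\co_\kk}$. Push $\mu$ forward to $\cS^*(V^+)(\C)$. Its mass on a component is a geometric intersection number, so it is algebraic and is the same on conjugate components.

Choose a negative line $W_1\subset V^+$ on which the lattice at $p$ is self-dual. Its Shimura variety meets every component, since $\det:\UU(W_1)\to\UU(1)$ is an isomorphism. So some $\Qb$-combination $\mathcal C$ of the components of $\cY_{W_1}$ has the same masses as $\mu$. Then
\[
[\hM\cdot\hZ(m,v,\varphi^+):\cS^*(V)]-[\hZ(m,v,\varphi^+):\mathcal C]=\sum_ic_i\alpha_i+\int f^\circ\,(\mu-\delta_{\mathcal C})
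\]
for finitely many constants $\alpha_i$, which we lift to $\C$. The right side gives a modular family of moderate growth.

By Propositions \ref{prop:pullback} and \ref{prop:one}, the terms involving $\mathcal C$ are congruent to the coefficients of the modular family $-\frac12\deg_\C(\mathcal C)\cE'_{W_1}$. Hence the first terms on the left also lift to a modular family of moderate growth.

Subtract from this family $\vartheta$ times the $\vec m'$-th coefficient of $C_V\cE'_V$. By Propositions \ref{prop:pullback} and \ref{prop:lower}, the coefficients of the difference are affine in $X$, and they reduce to those of the stated series.
\end{proof}

\subsection{The two inductions}

\begin{proof}[Proof of Theorem \ref{thm:local} for $W=V$]
We induct on $n$, starting from Proposition \ref{prop:one}. Let $n\ge2$.

If $m>0$ is a $p$-adic unit, then both $V$ and $L_p$ represent $m$. By weak approximation there is an $x\in V\cap L_p$ of norm $m$. The pair $(x,\varphi)$ is admissible for every $\varphi$, and $x$ splits each self-dual lattice that contains it. Proposition \ref{prop:rec}, Lemma \ref{lem:split} and the inductive hypothesis give
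\begin{equation}\label{units}
a(m,\varphi)=0\quad\text{if }\mathrm{ord}_p(m)=0 .
\end{equation}

Let $\lambda:\C/\LL\to\Qb$ be any $\Qb$-linear map. Nearly holomorphic forms for congruence subgroups are spanned by those with coefficients in $\Qb[X]$, and this $\Qb$-structure is stable under $\Gamma$. By Proposition \ref{prop:mod},
\[
f(\tau,\varphi)=\sum_m\big(\lambda a(m,\varphi)+X\lambda b(m,\varphi)\big)q^m=f_0(\tau,\varphi)+Xf_1(\tau,\varphi)
\]
is a modular family of weight $n$, with $f_0$ and $f_1$ meromorphic. Its exponents lie in $N^{-1}\Z$ for some $N$ prime to $p$.

By \eqref{units}, the function $f_0$ has period $N/p$. So $f(\tau+N/p)-f(\tau)$ is $X$ times a meromorphic function, and it has weight $n$ for a congruence subgroup. It must vanish, since otherwise its transformation law would make $c\bar\tau+d$ meromorphic for some $c\neq0$.

Apply this to both $\varphi$ and $\omega_V(w_D)\varphi$. The stabilizer of $f(\cdot,\varphi)$ in $\mathrm{SL}_2(\R)$ then contains a congruence subgroup, together with
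\[
\begin{pmatrix}1&N/p\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-DN/p&1\end{pmatrix}.
\]
The trace $2-DN^2/p^2$ is not an integer, because $D$ is squarefree. Hence no power of this element lies in $\mathrm{SL}_2(\Z)$, and the stabilizer is not discrete. It is closed and Zariski dense, so it is all of $\mathrm{SL}_2(\R)$.

An invariant function of nonzero weight is zero. Thus $f=0$ for every $\lambda$, and $a=b=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local} in general]
We use descending induction on the dimension of the subspace. Assume the theorem in dimension $r\ge2$. Let $W'$ have dimension $r-1$, with complement $U'$. We also induct on the valuation of the discriminant of $L_p\cap U'_p$.

Choose an $\co_{(p)}$-basis of $U'\cap L_p$. Let $x$ be its last vector, let $U$ be the span of the others, and put $W=U^\perp$. Write $x=x_0+u$. Condition (a) holds.

Choose $\varphi_U^p$ as in (b). Let $\varphi_W^p$ be the characteristic function of a compact open neighborhood of $x_0$ whose intersection with the sphere $Q=Q(x_0)$ lies in $K_W^px_0$. Then shrink $K^p$ so that it fixes $\varphi$.

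By the hypothesis on $W$, we have $a(m,\varphi)+b(m,\varphi)X=0$ for all rational $X>0$. So $a(m,\varphi)=0$. In Proposition \ref{prop:rec} we may take every $h^p$ to fix $\varphi_1,\dots,\varphi_{r-1}$.

The terms for which $h_pL_p\cap U'_p$ strictly contains $L_p\cap U'_p$ vanish by the second induction. By Lemma \ref{lem:witt}(1), the others sum to a positive rational multiple of $\Delta(W',L_p)$. Hence $\Delta(W',L_p)=0$.
\end{proof}

\section{Heights and derivatives of $L$-functions}

We return to the setting of the introduction, and take all $\varphi_i=\one_{\widehat L}$.

\subsection{The proof of Theorem \ref{A}}

\begin{lemma}\label{lem:ES}
Let $\hM$ be a product of $r-1$ arithmetic divisors with log-log singularities. For every cusp form $g$,
\[
\Big\langle\sum_m[\hM\cdot\hZ(m,v):\cY_W]q^m,\ g\Big\rangle_\Pet=[\hM\cdot\hth_\Pap(g):\cY_W].
\]
\end{lemma}

\begin{proof}
Subtract from $\hZ(m,v)$ the Pappas version of $\hZ^{\rm tot}(m)$, taken to be $0$ for $m<0$. The difference has the form
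\[
\sum_B\beta_B(m,v)\widehat B+(0,f_{m,v}).
\]
By \cite[Theorem 1.3]{ES}, for each $z$ in the interior, the series
\[
\sum_m\Big(\sum_B\beta_B(m,v)g_B(z)+f_{m,v}(z)\Big)q^m
\]
is modular and orthogonal to cusp forms. It has trivial principal part \cite[Theorem 1.1]{ES} and its lowering is a Siegel theta function, so it has moderate growth.

The series $\sum\hZ^{\rm tot}(m)q^m$ is a finite combination of fixed classes, with modular forms as coefficients. Combining this with Lemma \ref{lem:mod}, we find
\[
\sum_m|f_{m,v}(z)-f_{m,v}(z_0)|\,|q^m|\le(v+v^{-1})^AF(z).
\]
Here $z_0$ is a base point in the component of $z$, and $F$ has log-log growth.

Letting $z$ approach $B$ shows that $\sum\beta_Bq^m$ is modular and orthogonal to $g$. The same therefore holds for $\sum f_{m,v}(z)q^m$. As $F$ is integrable against $c_1(\hM)$, Fubini's theorem completes the proof.
\end{proof}

Apply Lemma \ref{lem:ES} to Theorem \ref{B}, one variable at a time. This gives the first formula of Theorem \ref{A}.

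For the second, substitute the definition of $\hth_\Pap(g_i)$ and expand. The $\Exc_\sigma$ are disjoint, and each $\hth_\Pap(g_i)$ is numerically trivial on them. So all mixed terms vanish. \qed

\begin{remark}\label{rem:old}
Let $r=1$ and $L=L_0\oplus\Lambda$. For $p\mid D$, let $\Phi_p^*$ and $\vartheta^{*,p}$ be the section and the theta series of the line $V^*$ in Proposition \ref{prop:one}. The section that is standard for $\mathrm{SL}_2(\Z_p)$ is
\[
\tfrac12(1+p^s)\Phi_p+\tfrac12(1-p^s)\Phi_p^*,
\]
as one sees by evaluating at $1$ and $w$. Its Eisenstein series $E^{\rm std}$ thus has derivative $E'-\sum_{p\mid D}\vartheta^{*,p}\log p$.

The exceptional sum in Theorem \ref{A} has exactly the effect of replacing $E'$ by this derivative. Unfolding gives $\langle E^{\rm std}(s)\theta_\Lambda,g\rangle_\Pet=L(\tilde g,\theta_\Lambda,2s)$. Since $\cY_W$ is a finite cover of $\cY_{\rm sm}$, we recover \eqref{old}.
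\end{remark}

\subsection{The proof of Theorem \ref{C}}\label{ss:C}

Let $E_k(s)$ be the Eisenstein series on $G_k$ attached to the self-dual lattice $L\cap W$, with $E_0=1$. Its constant term along the stabilizer of the last isotropic line is
\begin{equation}\label{const}
v_k^sE_{k-1}(s)+v_k^{k-r-s}\widetilde E_{k-1}(s).
\end{equation}
The two terms come from the Lagrangians that do and do not contain the line. As $v_k\to\infty$, the series $E_k$ differs from \eqref{const} by a rapidly decreasing function.

Witt's theorem gives $G_r(\A_f)=P_r(\A_f)\mathcal K$. So the section defining $E_r$ is determined up to a scalar by its character under $\mathcal K$ and the archimedean maximal compact subgroup. Hence $E_r(s)=\varepsilon(s)E_r(-s)$ for a scalar function with $\varepsilon(s)\varepsilon(-s)=1$, and
\[
\widetilde E_{r-1}(s)=\varepsilon(s)E_{r-1}(-s).
\]

For $k=r$, the expression \eqref{const} is holomorphic and zero at $s=0$. So is its image under $v_r\partial/\partial v_r$. Dividing the latter by $s$ and adding the two shows that $E_{r-1}$ is holomorphic at $0$. For $k<r$ the exponents in \eqref{const} are distinct at $s=0$. It follows that every $E_k$ with $k<r$ is holomorphic and nonzero there, and so $\varepsilon(0)=-1$.

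Put $\kappa=\varepsilon'(0)/2$. At $s=0$, the constant term of $E_r'$ is
\[
2\big(E'_{r-1}+\kappa E_{r-1}+E_{r-1}\log v_r\big).
\]
For $0<k<r$, that of $E_k'+\kappa E_k$ is $E'_{k-1}+\kappa E_{k-1}+E_{k-1}\log v_k+o(1)$.

On $\cS^*(W)$ we have
\[
\hZ(0,v)=-\hw_\Pap-(0,\log v)+X\sum_Bb_B\widehat B+(0,f_v),
\]
where $f_v\to0$ pointwise as $v\to\infty$. Moreover $|f_v|\le C\log(2+t)$, uniformly for $v\ge1$. Indeed, in the proof of Lemma \ref{lem:boundary} the terms with $c\ne0$ decrease with $v$. The other terms sum to a function of $t/v$, which by \eqref{poisson} is linear up to an error $O(\log(2+t/v))$. By dominated convergence,
\[
[\hM\cdot\hZ(0,v):\cY_W]=-[\hM\cdot\hw_\Pap:\cY_W]-\log v\int c_1(\hM)+o(1).
\]

Now start from Theorem \ref{B} for $W\subset W$. Set $m_r=0$ and compare the constant terms of the two expansions as $v_r\to\infty$. Then do the same with $m_{r-1}$, and so on. For $0\le k<r$ we obtain
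\[
[\hZ(m_1,v_1)\cdots\hZ(m_k,v_k)\,\hw_\Pap^{r-k}:\cY_W]=(-1)^k\deg_\C(\cY_W)\,(E'_k+\kappa E_k)_{\vec m}(\vec v,0).
\]
The case $k=0$ identifies $\kappa\deg_\C(\cY_W)$ with $[\hw_\Pap^r:\cY_W]$.

Multiply by $\prod\theta_\Lambda(\tau_i)$, and apply Proposition \ref{prop:pullback} and Lemma \ref{lem:ES}. This proves Theorem \ref{C} with $\hth_\Pap$ in place of $\hth$. The two versions agree, because at least one factor $\hw_\Pap$ occurs, and it is numerically trivial on $\Exc$. \qed

\end{document}
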